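\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\uu}{\mathfrak u}

\title[Dimension-free estimates for 1-symmetric bodies]{Dimension-free estimates for discrete Hardy--Littlewood averaging operators over all 1-symmetric convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the discrete Hardy--Littlewood maximal function whose supremum runs over all convex bodies invariant under permutations and sign changes of coordinates. We prove that it is bounded on $\ell^p(\ZZ^d)$ for every $p\in(1,\infty]$, uniformly in $d$. This contains the known theorems for cubes and Euclidean balls, covers all $\ell^q$ balls, and proves a conjecture of Niksi\'nski in a stronger form. An example shows that sign changes cannot be omitted. In $\RR^d$ we also obtain the full range $p>1$ for the dilates of any unconditional convex body.
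\end{abstract}
\maketitle

\section{Introduction and notation}

Stein \cite{St82} discovered that the maximal function over Euclidean balls in $\RR^d$ has $L^p$ bounds independent of $d$ for all $p>1$. Bourgain \cite{B1,B2} and Carbery \cite{Car} obtained such bounds for all symmetric convex bodies when $p>3/2$. The whole range $p>1$ was reached by M\"uller \cite{Mul} for $\ell^q$ balls with $q<\infty$, and by Bourgain \cite{B3} for cubes. Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW} took up the problem on $\ZZ^d$, and found a positive answer for cubes and a negative one for certain ellipsoids. We show that the positive answer depends only on the symmetries of the cube.

For a closed, origin-symmetric convex body $G\subset\RR^d$ and $t>0$ let
\[
\mathcal M_t^Gf(x)=\frac1{|tG\cap\ZZ^d|}\sum_{y\in tG\cap\ZZ^d}f(x-y),\qquad
M_t^Gf(x)=\frac1{|tG|}\int_{tG}f(x-y)\,dy.
\]
The body is \emph{unconditional} if it is invariant under sign changes of coordinates. It is \emph{1-symmetric} if it is also invariant under their permutations. Let $\mathcal F_d$ be the family of 1-symmetric convex bodies in $\RR^d$.

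\subsection{Maximal estimates}
In \cite[Theorem 3]{BMSW} the inequality
\begin{equation}\label{eq:one}
\big\|\sup_{t>0}|\mathcal M_t^Gf|\big\|_{\ell^p}\le C_p\|f\|_{\ell^p},
\end{equation}
with $C_p$ independent of $d$, was proved for cubes and $p>3/2$. Mirek, Szarek and Wr\'obel \cite{MSW} recently extended it to $p>1$. Stein's question about Euclidean balls was answered by Jin and Su \cite{JS} and by Hormozi, Niksi\'nski and Wr\'obel \cite{HNW}; the latter paper proves \eqref{eq:one} for all $p>1$.

For other $\ell^q$ balls the available results restrict the radii, see \cite{KMPW,KNW}. For general $G\in\mathcal F_d$ and $p\ge2$, Niksi\'nski \cite{Nik} treated dyadic radii and small radii. He conjectured that \eqref{eq:one} holds uniformly over $\mathcal F_d$ for $p\ge2$, and \cite{HNW} records this as open. Our main result proves the conjecture, extends it to $p>1$, and moves the supremum over the bodies inside the norm.

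\begin{theorem}\label{thm:main}
For every $p\in(1,\infty]$ there is $C_p>0$ such that for all $d\in\NN$ and $f\in\ell^p(\ZZ^d)$,
\[
\Big\|\sup_{G\in\mathcal F_d}\ \sup_{t>0}|\mathcal M_t^Gf|\Big\|_{\ell^p}\le C_p\|f\|_{\ell^p}.
\]
\end{theorem}

In particular \eqref{eq:one} holds for all $\ell^q$ balls, even with an additional supremum over $q\in[1,\infty]$. The range of $p$ is sharp, since the weak type $(1,1)$ constants for cubes are unbounded \cite{Ald,KMPW}. Permutation invariance cannot be dropped, because the ellipsoids in \cite[Theorem 2]{BMSW} are unconditional and give norms $\gtrsim_p(\log d)^{1/p}$. Whether sign changes are needed was asked in \cite[Section 1.3]{Nik}. They are, and without them the growth can be polynomial.

\begin{theorem}\label{thm:ex}
For every $d\ge3$ there is an origin-symmetric, permutation invariant convex body $G\subset\RR^d$ for which the best constant in \eqref{eq:one} is at least $\frac14\lfloor d/3\rfloor^{1/p}$, for all $p\in(1,\infty)$.
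\end{theorem}

\subsection{Applications and the continuous setting}
\begin{corollary}\label{cor}
Theorem \ref{thm:main} remains true, with the same constant, for the averages $M_t^G$ on $L^p(\RR^d)$. It also holds for the ergodic averages over $tG\cap\ZZ^d$ associated with any measure-preserving action of $\ZZ^d$ on a $\sigma$-finite measure space.
\end{corollary}

For the dilates of a single body in $\RR^d$, less symmetry suffices. The appendix proves the following by an independent argument.

\begin{theorem}\label{thm:unc}
For every $p\in(1,\infty]$ there is $C_p>0$ such that
$\|\sup_{t>0}|M_t^Gf|\|_{L^p}\le C_p\|f\|_{L^p}$
for all $d\in\NN$, all unconditional convex bodies $G\subset\RR^d$ and all $f\in L^p(\RR^d)$.
\end{theorem}

It is conjectured that Theorem \ref{thm:unc} holds for every symmetric convex body. We do not settle that conjecture.

\subsection{Overview of the methods}
We never compare the averages at neighbouring radii. In Section \ref{sec:lattice} we cover $G\cap\ZZ^d$ by boundedly many pieces. Each piece is dominated by a product measure $\rho^{\otimes d}$, up to a factor $e^{\eps\kappa}$, where $\kappa$ is roughly the number of nonzero coordinates. The measure $\rho$ comes from a finite list that depends only on the scale of $G$. It is found by means of the log-concave maximum likelihood estimator \cite{BJRP}.

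In Section \ref{sec:fourier} we remove the exponential loss by taking the Hoeffding expansion \cite{Hoe} of each piece around $\rho^{\otimes d}$. The body enters only through the coefficients. In low degrees these decay geometrically, and H\"older's inequality disposes of the supremum over $G$. The high degrees are exponentially small on $\ell^2$, except near the frequency $(\pi,\dots,\pi)$, which is also exceptional in \cite{Nik,HNW}. In Section \ref{sec:max} we sum the scales by Carbery's almost orthogonality principle \cite{Car}, following \cite[Proposition 4.2]{BMSW}.

Lemma \ref{lem:F} is close to the key idea of \cite{MSW}, where complex interpolation is applied to tensor powers of an affine family of probability measures. Both are related to Pisier's holomorphic semigroup theorem \cite{Pis}, which was used for cubes in \cite{B3}.

\subsection{Notation}
\begin{itemize}
\item The constants $C,c>0$, and those implicit in $\lesssim$ and $\simeq$, are absolute unless a dependence is indicated. We write $[m]=\{1,\dots,m\}$, $\ZZ_*=\ZZ\setminus\{0\}$ and $\chi(x)=(-1)^{x_1+\dots+x_d}$.
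\item Measures on lattices are identified with functions, and $\theta^{(m)}$ is the marginal of $\theta$ on the first $m$ coordinates. A function on $\ZZ$ is \emph{unimodal} if it is even and nonincreasing on $\NN_0$. The uniform probability measure on $[-N,N]\cap\ZZ$ is $\uu_N$.
\item We identify $\TT$ with $[-\pi,\pi)$, with normalized measure, and put $\hat f(\xi)=\sum_xf(x)e^{ix\cdot\xi}$.
\end{itemize}

\section{Proofs of Theorem \ref{thm:ex} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Let $G$ be the unit ball of the norm
\[
\max_i(x_i)_++\max_i(-x_i)_++\frac{|x|_1}{2d}.
\]
For an integer $1\le k\le d/3$ and $t_k=1+k/(2d)$, the set $t_kG\cap\ZZ^d$ consists of the vectors $\pm\one_S$ with $S\subseteq[d]$, $|S|\le k$. It has at most $4\binom dk$ elements. Let $f$ be the indicator of $\{x:\sum x_i=0,\ |x|_\infty\le N\}$. If $\sum x_i=k$ and $|x|_\infty<N$, then $\mathcal M_{t_k}^Gf(x)\ge1/4$. For each $k$ the number of such $x$ is $(1+o(1))\|f\|_p^p$ as $N\to\infty$. Summing over $k$ gives the claim.
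\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $f\in C_c(\RR^d)$, apply Theorem \ref{thm:main} to $f(y+\cdot/N)$ and integrate over $y\in[0,1/N)^d$. As $N\to\infty$, the resulting Riemann sums converge to $M_t^Gf$. Fatou's lemma and density give the first claim. The second follows by applying Calder\'on's transference argument, as in \cite[Section 5.3]{BMSW}, to finitely many bodies at a time.
\end{proof}

\section{Lattice point estimates}\label{sec:lattice}

\subsection{Scales and regular measures}
Let $A=G\cap\ZZ^d\ne\{0\}$ with $G\in\mathcal F_d$, and let $\mu_A=\one_A/|A|$. If $x\in A$, $y\in\ZZ^d$ and
\begin{equation}\label{eq:major}
\sum_i(|y_i|-t)_+\le\sum_i(|x_i|-t)_+\qquad\text{for all }t\in\NN_0,
\end{equation}
then $y$ lies in the convex hull of the signed permutations of $x$ (see \cite[Chapters 2 and 4]{MOA}), so $y\in A$. In particular, $\mu_A$ is nonincreasing in each $|x_i|$. As in \cite{Nik}, put $k=\max_{x\in A}|x|_1$ and $u=k/d$. Then \eqref{eq:major} gives
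\begin{equation}\label{eq:count}
|A|\ge(2\lfloor u\rfloor+1)^d,\qquad\text{and}\qquad |A|\ge2^k\binom dk\ \text{ if }u\le1.
\end{equation}
The \emph{scale} of $A$ is the number $\sigma\in2^{\ZZ}$ with $\sigma\le u<2\sigma$. Set
\[
\lambda=\min\{1,\sigma\},\qquad\Lambda=\max\{1,\sigma\},\qquad\kappa=\lambda d,
\]
\[
w(a)=\frac\lambda\Lambda\Big(1+\frac{|a|}\Lambda\Big)^{-6},\qquad W(a)=\frac1\lambda\Big(1+\frac{|a|}\Lambda\Big)^2.
\]
Points of $A$ have at most $2\kappa$ nonzero coordinates, and
\begin{equation}\label{eq:w}
\sum_{\ZZ_*}w\le\lambda,\qquad\sum_{\ZZ_*}wW\le1,\qquad\sum_{\ZZ}wW^2\le3/\lambda.
\end{equation}
A unimodal probability measure $\rho$ on $\ZZ$ is \emph{$K$-regular} if
\[
\rho\le Kw\ \text{ on }\ZZ_*,\qquad\rho(0)\le\min\{K/\Lambda,\,1-\lambda/K\}.
\]
Given a small $\gamma>0$, we put $b=\lceil\gamma\Lambda\rceil$ and divide $\ZZ$ into the \emph{blocks} $B_0=\{0\}$ and $B_l=\{a:(l-1)b<|a|\le lb\}$, $l\ge1$.

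\begin{lemma}\label{lem:lc}
Let $\rho$ be an even log-concave probability measure on $\ZZ$. Put $M=1/\rho(0)$, $\phi=\log(\rho(0)/\rho)$ and $s(\rho)=\sum|a|\rho(a)$. Then
\begin{equation}\label{eq:lc}
\rho(a)\le\rho(1)e^{1-|a|/(3M)}\quad(a\ne0),\qquad\sum\phi^2\rho\lesssim1,\qquad M\simeq\max\{1,s(\rho)\}.
\end{equation}
If $s(\rho)\simeq\sigma$, then $\rho$ is $K_0$-regular, with $K_0$ depending only on the implicit constants.
\end{lemma}
\begin{proof}
For $r=\lceil2M\rceil\le3M$ we have $\rho(r)\le1/(2r+1)\le\rho(0)/4$. So the slope of the convex function $\phi$ beyond $r$ is at least $1/(3M)$. This gives the first bound. It implies $\sum\phi^2\rho\lesssim\rho(0)\sum e^{-\phi/2}\lesssim1$ and $s(\rho)\lesssim\rho(1)M^2\le M$. Markov's inequality gives $M\le2(4s(\rho)+1)$.

If $s(\rho)\simeq\sigma$, then $M\simeq\Lambda$ and $\rho(1)\le\min\{s(\rho),1/M\}\lesssim\lambda/\Lambda$, so $\rho\lesssim w$ on $\ZZ_*$. Finally $1-\rho(0)\ge1/2$ if $M\ge2$, and otherwise $1-\rho(0)\ge\rho(1)\gtrsim s(\rho)\gtrsim\lambda$.
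\end{proof}

\subsection{Covering by product measures}
\begin{proposition}\label{prop:cover}
There is an absolute constant $K$ with the following property. For every $\eps>0$ there are $\kappa_0$ and $N_0$ such that, for all $d$ and $\sigma$ with $\kappa\ge\kappa_0$, there is a set $\mathcal R_\sigma$ of at most $N_0$ measures, all $K$-regular, satisfying
\[
\max_{\rho\in\mathcal R_\sigma}|A|\,\rho^{\otimes d}(x)\ge e^{-\eps\kappa}\qquad\text{for all $A$ of scale $\sigma$ and all }x\in A.
\]
\end{proposition}
\begin{proof}
Fix $A$ and $x\in A$. We first find an even log-concave probability measure $\rho$ with
\begin{equation}\label{eq:goal}
s(\rho)\simeq\sigma,\qquad|A|\rho^{\otimes d}(x)\ge e^{-\eps\kappa/2}.
\end{equation}
Let $g_s(a)=(1+2s)^{-1}(s/(1+s))^{|a|}$, so that $s\le s(g_s)\le2s$.

\emph{Case 1: $u\le u_0$, with $u_0$ small in terms of $\eps$.} Take $\rho=g_{u/2}$. Then $\rho^{\otimes d}(x)\ge e^{-k-uk/2}(u/2)^k$. By \eqref{eq:count} and $k!\le ek(k/e)^k$,
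\[
|A|\rho^{\otimes d}(x)\ge(ek)^{-1}(1-u)^ke^{-uk/2}.
\]
Since $\kappa\le k\le2\kappa$, this gives \eqref{eq:goal} for large $\kappa$.

\emph{Case 2: $|x|_1\le c_1k$, with $c_1$ a small absolute constant.} Take $\rho=g_s$ with $s=c_1u$. Then
\[
-d^{-1}\log\rho^{\otimes d}(x)\le\log(1+2s)+s\log(1+1/s).
\]
For small $c_1$, the right side is at most $u\log(2/u)$ if $u\le1$, and at most $\log\max\{3,u\}$ if $u\ge1$. By \eqref{eq:count}, $|A|\rho^{\otimes d}(x)\ge1$.

\emph{Case 3: $u>u_0$ and $|x|_1>c_1k$.} Let $\rho$ maximize $d^{-1}\sum_i\log\rho(x_i)-\sum_a\rho(a)$ among the even log-concave functions supported in $[-|x|_\infty,|x|_\infty]$. A maximizer exists by compactness. If $\rho e^{-t\psi}$ is admissible for small $t>0$, then
\begin{equation}\label{eq:mle}
\sum_a\psi(a)\rho(a)\le\frac1d\sum_i\psi(x_i).
\end{equation}
This applies to every even convex $\psi$, and also to $\psi=-\phi$, with $\phi$ as in Lemma \ref{lem:lc}. Hence $\rho$ is a probability measure, $s(\rho)\le|x|_1/d$, and
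\[
h:=\sum\phi\rho=\frac1d\sum_i\phi(x_i),\qquad\rho^{\otimes d}(x)=\rho(0)^de^{-dh}.
\]
If $\phi(1)>0$, we may take $\psi=-|a|$, and so $s(\rho)=|x|_1/d$. If $\phi(1)=0$, then $s(\rho)\ge2/3$, and \eqref{eq:lc} gives $|x|_1/d\le3M(1+h)\lesssim s(\rho)$. In both cases $s(\rho)\simeq\sigma$.

Remove from $\rho$ its outermost mass $\zeta\in(0,1/2)$, symmetrically, and normalize. This gives a unimodal probability measure $\rho'\le\rho/(1-\zeta)$, with support $[-n,n]$, say. For $0\le t<n$,
\[
\rho(|a|>t)-\rho'(|a|>t)=\zeta\rho'(|a|\le t)\ge\zeta\,\frac{2t+1}{2n+1}.
\]
The mean of the last expression over any range $t_0\le t<n$ is at least $\zeta/3$.

Let $Y$ have law $\rho'^{\otimes d}$, with $d$ large in terms of $\zeta$. By the Dvoretzky--Kiefer--Wolfowitz inequality, with probability at least $3/4$ the empirical distribution function of the $|Y_i|$ is uniformly within $\zeta/3$ of the true one. On this event, summing over $t\ge t_0$ and using \eqref{eq:mle} gives
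\[
\frac1d\sum_i(|Y_i|-t_0)_+\le\sum_a(|a|-t_0)_+\rho(a)\le\frac1d\sum_i(|x_i|-t_0)_+
\]
for all $t_0\in\NN_0$. Thus $Y\in A$ by \eqref{eq:major}.

By \eqref{eq:lc}, $\phi(Y_1)$ has mean at least $h-C\sqrt\zeta$ and bounded variance. So with probability at least $3/4$ we have $\sum\phi(Y_i)\ge d(h-C\sqrt\zeta)$, and hence $\rho'^{\otimes d}(Y)\le e^{C\sqrt\zeta d}\rho^{\otimes d}(x)$. The two events together give
\[
1/2\le|A|e^{C\sqrt\zeta d}\rho^{\otimes d}(x).
\]
As $\lambda\ge u_0/2$, a small $\zeta$ and a large $\kappa_0$ yield \eqref{eq:goal}.

\emph{Rounding.} By Lemma \ref{lem:lc}, $\rho$ is $K_0$-regular with $K_0$ absolute. Let $r(a)$ be the least multiple of $\gamma\lambda/\Lambda$ strictly greater than the maximum of $\rho$ on the block containing $a$. Put $\bar\rho(0)=r(0)$ and $\bar\rho=\min\{r,K_0w\}$ on $\ZZ_*$. Then $\bar\rho\ge\rho$ is unimodal, and
\[
\sum(\bar\rho-\rho)\le2(b-1)\rho(1)+\sum_{\ZZ}\min\{\gamma\lambda/\Lambda,K_0w\}\lesssim\sqrt\gamma\,\lambda.
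\]
For small $\gamma$, the normalization of $\bar\rho$ is therefore $2K_0$-regular and at least $e^{-\eps\lambda/2}\rho$. The function $r$ equals $\gamma\lambda/\Lambda$ outside the first $O_\gamma(1)$ blocks. On each of those it has $O_\gamma(1)$ possible values; for $B_0$ note that $1-K_0\lambda\le\rho(0)\le K_0/\Lambda$. So only $O_\gamma(1)$ measures arise.
\end{proof}

From now on \emph{regular} means $K$-regular. For $\rho$ regular and $A$ of scale $\sigma$, let $\nu=\nu_{A,\rho}$ be the restriction of $\mu_A$ to the set $\{|A|\rho^{\otimes d}\ge e^{-\eps\kappa}\}$. It is invariant under signed permutations and nonincreasing in each $|x_i|$, and
\begin{equation}\label{eq:pieces}
\nu\le e^{\eps\kappa}\rho^{\otimes d},\qquad\mu_A\le\sum_{\rho\in\mathcal R_\sigma}\nu_{A,\rho}.
\end{equation}

\subsection{Marginals}
The loss in \eqref{eq:pieces} can be distributed among the coordinates.

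\begin{proposition}\label{prop:marg}
For every $\alpha\in(0,1)$ there is $\eta>0$ such that the following holds if $\eps$ is small and $\kappa$ is large in terms of $\alpha$. For each regular $\rho$ there is a positive function $\rho_+\ge\rho$ with
\begin{equation}\label{eq:plus}
\sum\rho_+\le1+\alpha\lambda,\qquad\rho_+\lesssim w\ \text{ on }\ZZ_*,\qquad\rho_+(0)\lesssim1/\Lambda,
\end{equation}
such that $\nu_{A,\rho}^{(m)}\le2\rho_+^{\otimes m}$ for all $A$ of scale $\sigma$ and all $m\le\eta d$.
\end{proposition}
\begin{proof}
Let $1/\gamma$ be a large integer. If $b=1$, put $Z=B_0\cup\dots\cup B_{\gamma^{-2}}$, and for $a\in Z$ let $B(a)$ be the block containing $a$. If $b>1$, so that $\Lambda>1/\gamma$ and $\lambda=1$, put $Z=B_2\cup\dots\cup B_{\gamma^{-2}}$, and let $B(a)$ be the block preceding the one containing $a$. In both cases $|a'|\le|a|$ for $a'\in B(a)$, and $\sum_{a\notin Z}w(a)\lesssim\gamma\lambda$. With a large absolute constant $K_1$ define
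\[
\rho_+(a)=\frac{\rho(B(a))+K_1\eta\lambda}{|B(a)|}\quad(a\in Z),\qquad\rho_+(a)=K_1w(a)\quad(a\notin Z).
\]
Then $\rho_+\ge\rho$, and \eqref{eq:plus} holds if $\gamma$ is small in terms of $\alpha$, and $\eta$ in terms of $\gamma$.

Fix $a\in\ZZ^m$ with $j$ nonzero entries. Suppose first that $j>\eta\kappa$. Then $\lambda<1$ and $b=1$, and $e^{\eps/\eta}\rho\le\rho_+$ on $\ZZ_*$ for small $\eps$. So \eqref{eq:pieces} gives $\nu^{(m)}(a)\le\rho_+^{\otimes m}(a)$. From now on let $j\le\eta\kappa$. Put $T=\{i\in[m]:a_i\notin Z\}$ and $S=[m]\setminus T$. In both cases $|T|\le\eta\kappa$.

By regularity, for a suitable absolute $K_2$ the set
\[
\mathcal P=\{n\in\ZZ:\Lambda/(8K)-1<|n|\le K_2\Lambda\}
\]
has $\rho(\mathcal P)\ge1/2$. Let $N_B(y)$ count the coordinates of $y$ lying in $B$. Call $y\in\ZZ^{d-m}$ \emph{typical} if
\[
|N_B(y)-(d-m)\rho(B)|\le\eta\kappa\qquad\text{for }B=B_0,\dots,B_{\gamma^{-2}},\mathcal P.
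\]
Under $\rho^{\otimes(d-m)}$ each count has variance at most $d(1-\rho(0))\le K\kappa$. By Bernstein's inequality the atypical $y$ have measure at most $C\gamma^{-2}e^{-c\eta^2\kappa}\le e^{-\eps\kappa}$. By \eqref{eq:pieces} they contribute at most $\rho^{\otimes m}(a)$ to $\nu^{(m)}(a)=\sum_y\nu(a,y)$.

Let $X$ be uniform on $A$. Let $\mathcal G$ be the permutation invariant event that $N_{\mathcal P}(X)\ge d/3$ and $N_{B_l}(X)\le d\rho(B_l)+(K+2)\eta\kappa$ for all $l\le\gamma^{-2}$. It holds whenever the last $d-m$ coordinates are typical and at most $\eta\kappa$ of the first $m$ are nonzero. By the monotonicity of $\mu_A$, the typical $y$ therefore contribute at most
\[
\prod_{i\in S}|B(a_i)|^{-1}\cdot\PP\big(X_i\in B(a_i)\text{ for }i\in S,\ X_T=a_T,\ \mathcal G\big).
\]
Condition on $X_T$ and on the multiset of the other coordinates, which are then in uniformly random order. Reveal first the $X_i$ with $i\in S$ and $a_i=0$. Each vanishes with conditional probability at most $N_{B_0}/(d-|T|)$. Each remaining $X_i$, $i\in S$, lies in $B(a_i)$ with conditional probability at most $N_{B(a_i)}/(d-m)$. Since $|T|\le\eta\kappa$ and $\rho(B_l)\le K\lambda$ for $l\ge1$, on $\mathcal G$ these probabilities are at most $\rho(B(a_i))+C\eta\lambda$. It remains to prove
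\begin{equation}\label{eq:tail}
\PP\big(X_T=a_T,\ N_{\mathcal P}(X)\ge d/3\big)\le\prod_{i\in T}Cw(a_i).
\end{equation}

Give each $i\in T$ five partner coordinates outside $T$, all distinct. By exchangeability, the left side of \eqref{eq:tail} is at most $4^{5|T|}\PP(\mathcal E)$, where $\mathcal E$ is the event that $X_T=a_T$ and all partners take values in $\mathcal P$. Let
\[
r_i=\big\lfloor\tfrac16\max\{|a_i|,\Lambda/(8K)-1\}\big\rfloor.
\]
Since $a_i\notin Z$ and $\gamma$ is small, $r_i\gtrsim\Lambda+|a_i|$. In a point of $\mathcal E$ we may replace, for every $i\in T$, the coordinate $i$ and its partners by any six integers in $[-r_i,r_i]$. By \eqref{eq:major} the new point is in $A$.

Now fix all the other coordinates. If the resulting fibre of $A$ meets $\mathcal E$, it contains at most $|\mathcal P|^{5|T|}$ points of $\mathcal E$, and at least $\prod(2r_i)^6$ points that are nonzero on all of $T$. Hence
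\[
\PP(\mathcal E)\le\prod_{i\in T}\frac{C\Lambda^5}{(\Lambda+|a_i|)^6}\cdot\PP(X_i\ne0\text{ for all }i\in T).
\]
The last probability is at most $(2\lambda)^{|T|}$, by exchangeability. This proves \eqref{eq:tail}.
\end{proof}

\section{Fourier transform estimates}\label{sec:fourier}

Fix $p_1\in(1,2)$. We choose $\alpha$ small in terms of $p_1$, take $\eta$ from Proposition \ref{prop:marg}, and put
\[
\delta=\alpha\eta/2,\qquad J=\lfloor\delta\kappa\rfloor.
\]
After that we take $\eps$ sufficiently small, and then $\kappa$ sufficiently large.

Fix a scale $\sigma$ and a regular $\rho$. Let $\Theta$ be the finite family of all measures $\nu_{A,\rho}$ and $\chi\nu_{A,\rho}$ with $A$ of scale $\sigma$. Suprema over $\theta$ are taken over $\Theta$. Put
\[
\omega(\xi)=\lambda\min\{1,\Lambda^2\xi^2\}\quad(\xi\in\TT),\qquad\Omega(\xi)=\sum_{i=1}^d\omega(\xi_i)\le\kappa\quad(\xi\in\TT^d).
\]

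\begin{lemma}\label{lem:one}
For $\xi\in\TT$ and $a\in\ZZ$ we have $1-\cos(a\xi)\le2W(a)\omega(\xi)$ and
\[
\omega(\xi)\lesssim1-|\hat\rho(\xi)|\le1-\hat\rho(\xi)\lesssim\omega(\xi),\qquad|\hat\rho(\xi)|\lesssim(\Lambda|\xi|)^{-1}.
\]
\end{lemma}
\begin{proof}
The first bound is elementary, and with \eqref{eq:w} it gives $1-\hat\rho\lesssim\omega$. Write $\rho=\sum_Np_N\uu_N$ as a convex combination, so that $\rho(0)=\sum p_N/(2N+1)$. Then $|\hat\rho(\xi)|\le\rho(0)/|\sin(\xi/2)|$, which gives the last bound.

We also have $1-|\hat\uu_N(\xi)|\gtrsim\min\{1,N^2\xi^2\}$. If $\Lambda\le4K$, then $\sum_{N\ge1}p_N\ge1-\rho(0)\ge\lambda/K$. If $\Lambda>4K$, then $\sum_{N\le\Lambda/(8K)}p_N\le(\Lambda/(4K)+1)\rho(0)\le1/2$. In both cases $1-|\hat\rho|\gtrsim\omega$.
\end{proof}

\subsection{The expansion}
Let $E_i$ act on measures by summing out the $i$-th variable and replacing it by $\rho$. Put $\theta_j=(I-E_1)\cdots(I-E_j)\theta^{(j)}$. Expanding $\prod_i((I-E_i)+E_i)$ gives $\theta*f=\sum_{j=0}^dT_j^\theta f$, where $T_j^\theta$ is convolution with
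\[
\sum_{|S|=j}\theta_j(x_S)\prod_{i\notin S}\rho(x_i).
\]
In particular $T_0^\theta f=\theta(\ZZ^d)\,\rho^{\otimes d}*f$.

Let $\beta_a=\frac12(\one_{\{a\}}+\one_{\{-a\}})-\one_{\{0\}}$. For $a\in\ZZ_*^j$ let $j!\,F_j(a)$ be the coefficient of $z_1\cdots z_j$ in $(\rho+\sum_lz_l\beta_{a_l})^{\otimes d}$. The measure $\theta_j$ is invariant under signed permutations and sums to zero in each variable. Hence $\theta_j=\sum_a\theta_j(a)\beta_{a_1}\otimes\dots\otimes\beta_{a_j}$, and
\begin{equation}\label{eq:T}
T_j^\theta f=\sum_{a\in\ZZ_*^j}\theta_j(a)\,F_j(a)*f.
\end{equation}
The kernels $F_j(a)$ do not depend on $\theta$.

\begin{lemma}\label{lem:F}
For $j\ge1$ and $1<r\le2$,
\[
\|F_j(a)*f\|_r\le C_r^jW^{\otimes j}(a)\|f\|_r,\qquad|\widehat{F_j(a)}|\le C^jW^{\otimes j}(a)\min\{1,\Omega\}e^{-c\Omega}.
\]
\end{lemma}
\begin{proof}
For $n\in\ZZ$ let $\beta'_n=\frac12(\one_{\{n\}}+\one_{\{-n\}})-\rho$. By Lemma \ref{lem:one}, convolution with $\rho+z\beta_n'$ is a contraction on $\ell^2(\ZZ)$ for complex $|z|\le z_0:=c/W(n)$. For $0\le z\le1$ it is a contraction on $\ell^1(\ZZ)$, because the kernel is then a probability measure.

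Substitute $z=z_0\tanh^2(\pi\zeta/4)$ with $0\le\operatorname{Im}\zeta\le1$. Then $|z|\le z_0$, and $z\in[0,1]$ for real $\zeta$. Stein's interpolation theorem, followed by interpolation with $\ell^2$, gives a contraction on $\ell^r(\ZZ)$ whenever $\operatorname{Im}\zeta\le2/r'$. The corresponding values of $z$ cover a disc $|z|\le c_r/W(n)$.

The measure $\rho+\sum z_l\beta_{a_l}$ is the average of the $2j$ measures $\rho+2jz_l\beta'_{a_l}$ and $\rho-2jz_l\beta'_0$. So it is a contraction on $\ell^r(\ZZ)$ when $|z_l|\le c_r/(2jW(a_l))$, and its tensor power is a contraction on $\ell^r(\ZZ^d)$. Cauchy's inequality and $j^j\le e^jj!$ give the first bound.

Next, $|\hat\beta_n|\le2W(n)\omega$, $|\hat\rho|\le e^{-c\omega}$ and $\omega\le1$. Thus
\[
|\widehat{F_j(a)}|\le C^jW^{\otimes j}(a)\,\frac{\Omega^j}{j!}\,e^{-c\Omega},
\]
which implies the second bound with a smaller $c$.
\end{proof}

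\subsection{Low degrees}
\begin{lemma}\label{lem:coef}
For $\theta\in\Theta$ and $1\le j\le J$,
\[
|\theta_j|\le2(2\rho_+)^{\otimes j},\qquad\sum_{\ZZ_*^j}|\theta_j|W^{\otimes j}\le(C\alpha)^{j/2}.
\]
\end{lemma}
\begin{proof}
The first bound follows from $|\theta^{(i)}|\le2\rho_+^{\otimes i}$ and $\rho\le\rho_+$. Let $\rho'=\rho_+/\sum\rho_+$, and define $E_i'$ and $\theta_i'$ with $\rho'$ in place of $\rho$. For $g$ on $\ZZ^m$ put $\|g\|^2=\sum g^2/\rho'^{\otimes m}$. The expansion of $\theta^{(m)}$ around $\rho'^{\otimes m}$ is orthogonal in this norm. So Proposition \ref{prop:marg} gives
\[
\binom mi\|\theta_i'\|^2\le\|\theta^{(m)}\|^2\le2(1+\alpha\lambda)^m\qquad(i\le m\le\eta d).
\]
For $1\le i\le J$ take $m=\lceil i/(\alpha\lambda)\rceil\le\eta d$. Since $\binom mi\ge(m/i)^i$, we get $\|\theta_i'\|^2\le2e(e\alpha\lambda)^i$. This also holds for $i=0$. Moreover $\|\rho'-\rho\|^2=\sum\rho^2/\rho'-1\le\alpha\lambda$. Writing $I-E_i=(I-E_i')+(E_i'-E_i)$, we obtain
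\[
\|\theta_j\|\le\sum_{i=0}^j\binom ji\|\theta_i'\|\,\|\rho'-\rho\|^{j-i}\le(C\alpha\lambda)^{j/2}.
\]
Finally $\sum_{\ZZ_*}\rho'W^2\lesssim1/\lambda$ by \eqref{eq:w} and \eqref{eq:plus}, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

The following observation removes the supremum. Let $h$ range over functions on $\ZZ_*^j$ with $|h|\le D_0w^{\otimes j}$ and $\sum|h|W^{\otimes j}\le D_1$. Let $g_a$ be functions with $\|g_a\|_r\le D_2W^{\otimes j}(a)$. Then
\begin{equation}\label{eq:sup}
\Big\|\sup_h\Big|\sum_ah(a)g_a\Big|\Big\|_r\le D_0^{1/r}D_1^{1/r'}D_2.
\end{equation}
Indeed, H\"older's inequality gives the pointwise bound
\[
\Big|\sum_ah(a)g_a\Big|^r\le D_1^{r-1}D_0\sum_a(wW^{1-r})^{\otimes j}(a)|g_a|^r.
\]
The right side does not depend on $h$, and we sum it over $\ZZ^d$ using \eqref{eq:w}.

Apply \eqref{eq:sup} to \eqref{eq:T}, using Lemmas \ref{lem:F} and \ref{lem:coef}. If $\alpha$ is small enough in terms of $p_1$, then for $0\le j\le J$,
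\begin{equation}\label{eq:low}
\big\|\sup_\theta|T_j^\theta f|\big\|_{p_1}\lesssim2^{-j}\|f\|_{p_1},\qquad
\big\|\sup_\theta|T_j^\theta f|\big\|_2\lesssim2^{-j}\|e^{-c\Omega}\hat f\|_2.
\end{equation}
For $j\ge1$ the factor $\min\{1,\Omega\}$ may be inserted in the last norm.

\subsection{High degrees}
Put $L_\theta=\sum_{j\le J}T_j^\theta$. Let $\TT_+$ be the set of $\xi\in\TT^d$ having at least $d/2$ coordinates with $|\xi_i|\le\pi/2$. If $\hat f$ vanishes on $\TT_+$, then $\widehat{\chi f}$ is supported in $\TT_+$.

\begin{proposition}\label{prop:high}
If $\hat f$ is supported in $\TT_+$, then
\[
\big\|\sup_\theta|\theta*f-L_\theta f|\big\|_2\lesssim e^{-c\delta\kappa}\big\|\min\{1,\Omega\}^{1/2}\hat f\big\|_2.
\]
\end{proposition}
\begin{proof}
We work in $\mathcal H=L^2(\rho^{\otimes d})$. Let $\Pi_j$ be the orthogonal projection onto Hoeffding degree $j$, and let $\Pi=\sum_{j>J}\Pi_j$. Let $\mathcal S$ be the average over signed permutations, an orthogonal projection commuting with each $\Pi_j$. By \eqref{eq:pieces}, $D=\theta/\rho^{\otimes d}$ satisfies $\|D\|_{\mathcal H}^2\le e^{\eps\kappa}$, and $\mathcal SD=D$. Therefore
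\[
|\theta*f(x)-L_\theta f(x)|=|\langle f(x-\cdot),\Pi D\rangle|\le e^{\eps\kappa/2}\|\Pi\mathcal Sf(x-\cdot)\|_{\mathcal H}.
\]
Put $e_\xi(y)=e^{iy\cdot\xi}$. By Plancherel's theorem, and since $\eps$ is small in terms of $\delta$, it suffices to find an absolute $z>1$ such that
\begin{equation}\label{eq:char}
\|\Pi\mathcal Se_\xi\|_{\mathcal H}^2\lesssim z^{-\delta\kappa}\min\{1,\Omega(\xi)\},\qquad\xi\in\TT_+.
\end{equation}

Let $N_z(g)=\sum_jz^j\|\Pi_jg\|^2$. This quantity is multiplicative under tensor products and is not increased by $\mathcal S$. Pair each coordinate with $|\xi_i|>\pi/2$ with its own coordinate $i'$ having $|\xi_{i'}|\le\pi/2$. Write $c_i(a)=\cos(a\xi_i)$. Then $\mathcal Se_\xi$ is the image under $\mathcal S$ of a tensor product. Its factors are $c_i$ for each unpaired $i$, and $g=\frac12(c_i\otimes c_{i'}+c_{i'}\otimes c_i)$ for each pair.

For an unpaired $i$ we have $|\xi_i|\le\pi/2$, so Lemma \ref{lem:one} gives
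\[
\|c_i\|^2=\tfrac12(1+\hat\rho(2\xi_i))\le1-c\,\omega(\xi_i),\qquad\|c_i-1\|^2\lesssim\omega(\xi_i).
\]
For a pair, $\langle c_i,c_{i'}\rangle=\frac12\big(\hat\rho(|\xi_i|+|\xi_{i'}|)+\hat\rho(|\xi_i|-|\xi_{i'}|)\big)$, and $|\xi_i|+|\xi_{i'}|\in[\pi/2,3\pi/2]$. Hence
\[
\|g\|^2\le\tfrac12(1+\langle c_i,c_{i'}\rangle^2)\le1-c\lambda,\qquad\|g-1\|^2\lesssim\lambda,
\]
the latter because $g(0,0)=1$. Every factor $g$ of either kind has degree at most two, so $N_z(g)\le\|g\|^2+(z^2-1)\|g-1\|^2$. This is at most $1$ for some absolute $z>1$. Thus $N_z(\mathcal Se_\xi)\le1$, and
\[
\|\Pi\mathcal Se_\xi\|^2\le z^{-J-1}\Big(1-\prod_i\hat\rho(\xi_i)^2\Big).
\]
This implies \eqref{eq:char}.
\end{proof}

\subsection{One large frequency}
The bounds so far give no decay when a single $|\xi_i|$ is much larger than $1/\Lambda$. For this we use the monotonicity of $\nu$.

\begin{proposition}\label{prop:large}
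If $\tau\ge\pi^2$ and $\hat f$ is supported in $\{\xi\in\TT_+:\Lambda|\xi|_\infty\ge\tau\}$, then $\|\sup_\theta|\theta*f|\|_2\lesssim\tau^{-c\delta}\|f\|_2$.
\end{proposition}
\begin{proof}
We may assume $\|f\|_2=1$ and $\tau\le\pi\Lambda$. Then $\lambda=1$, $\kappa=d$, and $\rho_+\lesssim w$ on all of $\ZZ$. Let $\uu=\uu_r$ with $r=\lfloor\Lambda/\sqrt\tau\rfloor\ge1$, so that $w*\uu\lesssim w$. Each $\xi$ in the support of $\hat f$ has a coordinate with
\begin{equation}\label{eq:coord}
|\hat\uu(\xi_i)|+|\hat\rho(\xi_i)|\lesssim\tau^{-1/2}.
\end{equation}
If a measure is unimodal in a variable, a unit shift in that variable changes it in $\ell^1$ by twice the value at $0$ of the corresponding marginal. Since $\nu^{(1)}(0)+\rho(0)\lesssim1/\Lambda$, we get
\begin{equation}\label{eq:shift}
\|g-g*\uu^{\otimes j}\|_1\lesssim j\tau^{-1/2}\qquad\text{for }g=\nu^{(i)}\otimes\rho^{\otimes(j-i)}.
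\end{equation}

We claim that $\|\sup_\theta|T_j^\theta f|\|_2\le C^{j+1}\tau^{-1/8}$ for $j\le J$. For $j=0$ this follows from \eqref{eq:coord}. Let $j\ge1$ and $\theta=\nu$, and put $h=\nu_j-\nu_j*\uu^{\otimes j}$. Then $|h|\le C^jw^{\otimes j}$, and $\|h\|_1\le C^j\tau^{-1/2}$ by \eqref{eq:shift}. By Cauchy--Schwarz and \eqref{eq:w}, $\sum|h|W^{\otimes j}\le C^j\tau^{-1/4}$. So by \eqref{eq:sup} the contribution of $h$ to \eqref{eq:T} is at most $C^j\tau^{-1/8}$.

The contribution of $\nu_j*\uu^{\otimes j}$ is \eqref{eq:T} with each $\beta_{a_l}$ replaced by $\beta_{a_l}*\uu$. Every term of the new multiplier contains one of the two factors in \eqref{eq:coord}. As in Lemma \ref{lem:F}, the multiplier is therefore at most $C^jW^{\otimes j}(a)\tau^{-1/2}$, and \eqref{eq:sup} applies again.

Now let $\theta=\chi\nu$. On each line in the direction of the $(i+1)$-st coordinate, $\nu$ is a multiple of the indicator of a symmetric interval. Summing $\chi\nu$ along these lines gives
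\[
|\theta^{(i)}(a)|\le\nu^{(i+1)}(a,0)\lesssim\Lambda^{-1}\rho_+^{\otimes i}(a).
\]
Hence $|\theta_j|\le C^jw^{\otimes j}/\tau$, and \eqref{eq:sup} proves the claim.

Combining the claim with \eqref{eq:low} and Proposition \ref{prop:high}, we get
\begin{equation}\label{eq:first}
\big\|\sup_\theta|\theta*f|\big\|_2\lesssim\tau^{-c}+e^{-c\delta d}.
\end{equation}
On the other hand $\nu\le C^dw^{\otimes d}$, so
\[
|\nu*f|\le C^dw^{\otimes d}*|\uu^{\otimes d}*f|+\|\nu-\nu*\uu^{\otimes d}\|_1^{1/2}\big(C^dw^{\otimes d}*|f|^2\big)^{1/2}.
\]
By \eqref{eq:coord} and \eqref{eq:shift}, $\|\sup_\nu|\nu*f|\|_2\le C^d\tau^{-1/4}$. The same holds for $|(\chi\nu)*f|=|\nu*(\chi f)|$, because $\Lambda|\xi|_\infty\ge\tau/2$ on the support of $\widehat{\chi f}$. We use this bound when $\tau>C^{8d}$, and \eqref{eq:first} otherwise.
\end{proof}

\section{Maximal estimates: proof of Theorem \ref{thm:main}}\label{sec:max}

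By interpolation with $\ell^\infty$ we may assume $1<p<2$. Fix $1<p_1<p_0<p$ and keep the notation of Section \ref{sec:fourier}.

\subsection{A single scale}
\begin{proposition}\label{prop:single}
If $\eps$ is small enough in terms of $p_0$ and $p_1$, then $\|\sup_\theta|\theta*f|\|_{p_0}\lesssim\|f\|_{p_0}$.
\end{proposition}
\begin{proof}
Put
\[
\mathcal E_\theta f=\theta*f-L_\theta f-\chi L_{\chi\theta}(\chi f).
\]
By \eqref{eq:low} and interpolation, the suprema of the last two terms are bounded on $\ell^{p_1}$ and on $\ell^{p_0}$. With \eqref{eq:pieces}, this shows that $\sup_\theta|\mathcal E_\theta f|$ has norm $\lesssim e^{\eps\kappa}$ on $\ell^{p_1}$.

On $\ell^2$ its norm is $\lesssim e^{-c\delta\kappa}$. Indeed, since $\mathcal E_\theta f=\chi\mathcal E_{\chi\theta}(\chi f)$, we may assume that $\hat f$ is supported in $\TT_+$. Proposition \ref{prop:high} then controls $\theta*f-L_\theta f$. The remaining term is controlled by \eqref{eq:low}, since $\Omega\ge\kappa/2$ on the support of $\widehat{\chi f}$. Interpolation gives a uniform bound on $\ell^{p_0}$ once $\eps/\delta$ is small.
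\end{proof}

\subsection{A diffusion semigroup that preserves parity}
Let $U$ be one step of the simple random walk, with multiplier $d^{-1}\sum\cos\xi_i$. Let $P_t=\exp(-td(I-U^2))$, with multiplier $e^{-t\psi}$. This is a symmetric diffusion semigroup. It satisfies $\chi P_t\chi=P_t$, while $\chi U\chi=-U$. On $\TT_+$ the multiplier of $I+U$ is at least $1/2$, so $\psi(\xi)\simeq|\xi|^2$ there. Put $v=\lambda\Lambda^2$ and
\[
H_\theta=\big(\theta(\{\chi=1\})I+\theta(\{\chi=-1\})U\big)P_v.
\]

\begin{proposition}\label{prop:band}
If $\hat f$ is supported in $\{R\le v\psi\le2R\}$, then
\[
\big\|\sup_\theta|\theta*f-H_\theta f|\big\|_2\lesssim\min\{R,R^{-1}\}^{c\delta}\|f\|_2.
\]
\end{proposition}
\begin{proof}
Since $\chi H_\theta\chi=H_{\chi\theta}$, we may assume that $\hat f$ is supported in $\TT_+$. Then $v|\xi|^2\simeq R$ on the support.

Let $R\le1$, so that $\Omega\lesssim R$. By \eqref{eq:low} and Proposition \ref{prop:high}, $\sup_\theta|\theta*f-T_0^\theta f|$ has norm $\lesssim R^{1/2}\|f\|_2$. The multipliers of $\rho^{\otimes d}$, $P_v$ and $U$ are all $1+O(R)$; for $U$ we use $vd\ge1$. This bounds $T_0^\theta f-H_\theta f$.

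Let $R\ge1$. Then $\sup_\theta|H_\theta f|$ has norm $\lesssim e^{-R}\|f\|_2$. By \eqref{eq:low} and Proposition \ref{prop:high},
\[
\big\|\sup_\theta|\theta*f|\big\|_2\lesssim\|e^{-c\delta\Omega}\hat f\|_2.
\]
This suffices for bounded $R$, and for the part of $\hat f$ on which $\Omega\ge R^{1/2}$. On the remaining part, the inequality $v|\xi|^2\le\Omega\max\{1,\Lambda^2|\xi|_\infty^2\}$ gives $\Lambda|\xi|_\infty\gtrsim R^{1/4}$ for large $R$. There Proposition \ref{prop:large} applies.
\end{proof}

\subsection{An almost orthogonality principle}
For any symmetric diffusion semigroup $P_t$, both $\sup_t|P_tf|$ and $(\int_0^\infty t|\partial_tP_tf|^2dt)^{1/2}$ are bounded on $L^r$, $1<r<\infty$, with constants depending only on $r$ \cite[Chapters III and IV]{St70}. The next lemma is a form of \cite[Theorem 2]{Car} and \cite[Proposition 4.2]{BMSW}.

\begin{lemma}\label{lem:ao}
On $\ZZ^d$ or $\RR^d$, let $P_t$ be a symmetric diffusion semigroup with multipliers $e^{-t\psi}$, where $\psi>0$ a.e. Let $v_n>0$ satisfy $2\le v_{n+1}/v_n\le4$ for $n\in\ZZ$, and let $\mathcal U_n$ be countable sets. For $\iota\in\mathcal U_n$ let $T_\iota=M_\iota-H_\iota$ be a difference of convolutions with finite positive measures. Suppose that $1<p_0<p<2$, that $c_0\in(0,1)$, and that
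\begin{itemize}
\item[(a)] $\|\sup_n\sup_{\mathcal U_n}|H_\iota f|\|_p\le C_0\|f\|_p$;
\item[(b)] $\|\sup_{\mathcal U_n}|T_\iota f|\|_{p_0}\le C_0\|f\|_{p_0}$ for each $n$;
\item[(c)] $\|\sup_{\mathcal U_n}|T_\iota f|\|_2\le C_0\min\{R,R^{-1}\}^{c_0}\|f\|_2$ whenever $\hat f$ is supported in $\{R\le v_n\psi\le2R\}$.
\end{itemize}
Then $\sup_n\sup_{\mathcal U_n}|M_\iota f|$ is bounded on $L^p$, with norm depending only on $p_0,p,c_0,C_0$.
\end{lemma}
\begin{proof}
Keep finitely many $\iota$, so that the norm $B$ of $\sup_\iota|T_\iota f|$ on $L^p$ is finite. The map $(g_n)\mapsto(\sup_{\mathcal U_n}|T_\iota g_n|)$ is bounded on $L^{p_0}(\ell^{p_0})$ by (b). By positivity its norm on $L^p(\ell^\infty)$ is at most $B+2C_0$. Interpolation bounds its norm on $L^r(\ell^2)$, for some $r\in(p_0,p)$, by a multiple of $(1+B)^{1/2}$.

Let $S_n=P_{v_{n-1}}-P_{v_n}$. Then $\sum S_n=I$ on $L^2$, and $(\sum|S_nf|^2)^{1/2}$ is dominated by a multiple of the square function of the semigroup. Hence
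\[
\mathcal Q_jf=\Big(\sum_n\sup_{\mathcal U_n}|T_\iota S_{n+j}f|^2\Big)^{1/2}
\]
has norm $\lesssim(1+B)^{1/2}$ on $L^r$. Put $m_n=\min\{v_n\psi,(v_n\psi)^{-1}\}$. Summing (c) over dyadic $R$ gives $\|\sup_{\mathcal U_n}|T_\iota g|\|_2\lesssim\|m_n^{c_0/2}\hat g\|_2$. The multiplier of $S_n$ is $O(m_n)$, and $m_nm_{n+j}\le2^{-|j|}$. So $\mathcal Q_j$ has norm $\lesssim2^{-c_0|j|/4}$ on $L^2$. Interpolating to $L^p$ and summing over $j$ gives $B\lesssim(1+B)^{1/2}$. Thus $B\lesssim1$, and (a) completes the proof.
\end{proof}

\subsection{Conclusion}
Fix $\eps$ as above, depending only on $p$. Take $\kappa_0$ so large that all preceding results hold for $\kappa\ge\kappa_0$. The family $\mathcal F_d$ is dilation invariant, so we must bound $\sup_A\mu_A*|f|$. The set $A=\{0\}$ is harmless.

If $d<\kappa_0$, then \eqref{eq:count} gives $\mu_A\le(3d)^d\uu_k^{\otimes d}$, and the classical maximal theorem applies. Let $d\ge\kappa_0$. The sets with $\kappa<\kappa_0$ have $k<2\kappa_0$. They are unions of orbits indexed by partitions of integers below $2\kappa_0$, so there are only $O_p(1)$ of them.

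For each remaining scale $\sigma=2^n$, let $\mathcal U_n$ consist of the measures $\nu_{A,\rho}$ with $A$ of scale $\sigma$ and $\rho\in\mathcal R_\sigma$. Put $\mathcal U_n=\emptyset$ for the other $n$. Apply Lemma \ref{lem:ao} with $M_\nu f=\nu*f$, with $H_\nu$ and $P_t$ as above, and with $v_n=\max\{2^n,4^n\}$. Condition (a) holds because $|H_\nu f|\le\sup_tP_t(|f|+U|f|)$. Conditions (b) and (c) follow from Propositions \ref{prop:single} and \ref{prop:band}, applied to each of the at most $N_0$ measures $\rho$. Hence $\sup_n\sup_{\mathcal U_n}\nu*|f|$ is bounded on $\ell^p$ with a constant depending only on $p$. By \eqref{eq:pieces}, Theorem \ref{thm:main} follows.\qed

\appendix
\section{Unconditional bodies in $\RR^d$: proof of Theorem \ref{thm:unc}}

After a diagonal change of variables, the uniform probability measure $\mu$ on $G$ has identity covariance. Let $\mu_t$ be its dilate by $t$, and let $m=\hat\mu$. The one-dimensional marginals of $\mu$ are even and log-concave with variance one. Consequently (see \cite{B1}) their densities are $O(1)$, and for $1\le t\le2$ and $k\in\NN$,
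\begin{equation}\label{eq:bour}
|m(\xi)|\lesssim|\xi|^{-1},\quad|m(\xi)-1|\lesssim|\xi|,\quad|\partial_tm(t\xi)|\lesssim1,\quad|\partial_t^km(t\xi)|\lesssim_k|\xi|^k.
\end{equation}
Let $\Gamma_u$ be the Gaussian density with covariance $uI$. Fix $1<p_1<p_0<p<2$. By density it suffices to estimate continuous, compactly supported $f$.

\emph{Step 1: Fisher information.} For $1\le t\le2$ and $g=\mu_t*\Gamma_u$,
\begin{equation}\label{eq:fisher}
\int\frac{\nabla g\otimes\nabla g}{g}\le Cu^{-1/2}I.
\end{equation}
Indeed, the matrix is diagonal because $G$ is unconditional. Write $\mu_t$ as a mixture of uniform measures on chords parallel to $e_i$. By convexity of $(a,b)\mapsto a^2/b$, the $i$-th diagonal entry is at most the average of the one-dimensional Fisher informations of these measures after Gaussian smoothing.

For a chord of length $L$ this information is $\lesssim1/(L\sqrt u)$. If $L\le\sqrt u$, it is at most that of the Gaussian, namely $1/u$. If $L>\sqrt u$, let $y\sqrt u$ be the signed distance to the nearer endpoint. The smoothed density is $\gtrsim L^{-1}e^{-(|y|+1)^2/2}$, and its derivative is $O(L^{-1}u^{-1/2}e^{-y^2/2})$, which gives the bound. Finally, the average of $1/L$ equals $|tG\cap e_i^\perp|/|tG|\lesssim1$.

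\emph{Step 2: changing the smoothing.} Let $0\le f\not\equiv0$ and $g_u^t=\mu_t*\Gamma_u*f$. Write $g_u^t=K_u*F_u$, with $K_u=\mu_t*\Gamma_{u/2}$ and $F_u=\Gamma_{u/2}*f$. Then
\[
2\partial_ug_u^t=\Delta g_u^t=\sum_i\partial_iK_u*\partial_iF_u.
\]
The function $(a,b)\mapsto a^2b^{p_1-2}$ is convex on $\RR\times(0,\infty)$. Jensen's inequality with respect to $K_u(y)\,dy$, followed by \eqref{eq:fisher}, gives
\begin{align*}
\int(\Delta g_u^t)^2(g_u^t)^{p_1-2}&\le\iint\frac{\langle\nabla K_u(y),\nabla F_u(x)\rangle^2}{K_u(y)}F_u(x)^{p_1-2}\,dy\,dx\\
&\lesssim u^{-1/2}\int|\nabla F_u|^2F_u^{p_1-2}.
\end{align*}
(A one-dimensional inequality of this kind, with exponent $1$ in place of $p_1$, appears in \cite{BCG}.) The last integral equals $-C_{p_1}\partial_u\|F_u\|_{p_1}^{p_1}$. By Cauchy--Schwarz in $u$, for $0<s\le r$,
\begin{equation}\label{eq:hell}
\big\|(g^t_{s^2})^{p_1/2}-(g^t_{r^2})^{p_1/2}\big\|_2^2\lesssim_{p_1}r^2s^{-1}\|f\|_{p_1}^{p_1}.
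\end{equation}

\emph{Step 3: discretization.} For $0<s\le1$ let $B(s)$ be the norm on $L^{p_1}$ of $f\mapsto\sup_{1\le t\le2}|g^t_{s^2}|$. We show that $B(s)\lesssim s^{-3\eps}$ for each $\eps\in(0,1)$. In this step constants depend on $p_1$ and $\eps$.

Let $I_l$ denote interpolation in $t\in[1,2]$ by polynomials of degree $k$, at $k+1$ equally spaced nodes in each dyadic interval of length $2^{-l}$. For fixed $t$, the operator $f\mapsto g^t_{s^2}-I_lg^t_{s^2}$ has norm $O_k(1)$ on $L^1$. By \eqref{eq:bour} it has norm $O_k((2^{-l}/s)^{k+1})$ on $L^2$. Since $I_{l+1}-I_l=I_{l+1}(\mathrm{Id}-I_l)$ involves only $O_k(2^l)$ nodes,
\[
\big\|\sup_t|(I_{l+1}-I_l)g^t_{s^2}|\big\|_{p_1}\lesssim_k2^l(2^{-l}/s)^{2(k+1)/p_1'}\|f\|_{p_1}.
\]
For $k$ large, the sum over all $l$ with $2^{-l}\le s^{1+\eps}$ is $O(\|f\|_{p_1})$. So there is a set $\mathcal D\subset[1,2]$ of $O(s^{-1-\eps})$ nodes such that
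\[
\big\|\sup_t|g^t_{s^2}|\big\|_{p_1}\lesssim\big\|\max_{t\in\mathcal D}|g^t_{s^2}|\big\|_{p_1}+\|f\|_{p_1}.
\]
In particular $B(s)\lesssim s^{-2}$. For $f\ge0$ and $r=s^{1-\eps}$ we have
\[
\max_{t\in\mathcal D}(g^t_{s^2})^{p_1}\le2\sup_t(g^t_{r^2})^{p_1}+2\sum_{t\in\mathcal D}\big|(g^t_{s^2})^{p_1/2}-(g^t_{r^2})^{p_1/2}\big|^2.
\]
Thus \eqref{eq:hell} yields $B(s)\lesssim B(s^{1-\eps})+s^{-3\eps}$. The function $\tilde B(s)=s^{3\eps}B(s)$ therefore satisfies $\tilde B(s)\le\frac12\tilde B(s^{1-\eps})+O(1)$ for small $s$, and is bounded for the other $s$. Iteration shows that it is bounded.

\emph{Step 4: conclusion.} Let $\hat f$ be supported in $R\le|\xi|\le2R$. From \eqref{eq:bour} and the inequality $\sup_{[1,2]}|\varphi|^2\le|\varphi(1)|^2+2\int_1^2|\varphi\varphi'|$ we obtain
\begin{equation}\label{eq:cband}
\big\|\sup_{1\le t\le2}|\mu_t*f-\Gamma_1*f|\big\|_2\lesssim\min\{R,R^{-1/2}\}\|f\|_2.
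\end{equation}
Summing over dyadic $R$ shows that $\sup_{1\le t\le2}|\mu_t*(\Gamma_{s^2}-\Gamma_{4s^2})*f|$ has norm $\lesssim s^{1/2}$ on $L^2$. Interpolate with Step 3, taking $\eps$ small, and sum over dyadic $s$. This bounds $\sup_{1\le t\le2}|\mu_t*f|$ on $L^{p_0}$.

Now apply Lemma \ref{lem:ao} with $P_uf=\Gamma_u*f$, $v_n=4^n$, $\mathcal U_n=[2^n,2^{n+1})\cap\mathbb Q$, $M_tf=\mu_t*f$ and $H_t=P_{v_n}$. Conditions (b) and (c) follow by scaling from the last bound and \eqref{eq:cband}. This proves the theorem for $1<p<2$, and interpolation with $L^\infty$ gives the rest.\qed

\end{document}
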